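\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\cc}{\mathfrak c}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\Pw}{\mathcal P(\omega)}
\newcommand{\Gh}{\widehat G}
\newcommand{\res}{\mathord\restriction}

\title{The Main Gap for $\aleph_0$-saturated models has no absolute dividing line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shelah asked for a Main Gap theorem for the $\aleph_0$-saturated models of a countable theory. We show that no absolute property of theories separates structure from non-structure for this class. For each $m\ge1$ we construct a countable, unidimensional, superstable theory whose number of $\aleph_0$-saturated models of size $\lambda\ge 2^{\aleph_0}$ is $2^{2^{\aleph_0}}$ if $2^{\aleph_0}<\aleph_m$, and is $2^\lambda$ otherwise. For a further theory, the answer is not determined even by cardinal arithmetic.
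\end{abstract}

\section{Introduction}

Shelah's Main Gap \cite{Shc} divides the countable, complete theories into two classes. If $T$ is superstable, has NDOP and NOTOP, and is shallow, then its models are described by invariants, and it has fewer than $\beth_{\omega_1}(|\alpha|+\aleph_0)$ models of size $\aleph_\alpha$. Every other theory has $2^\lambda$ models of each uncountable size $\lambda$. The conditions separating the two cases are absolute properties of $T$, so the side on which a theory falls cannot be changed by forcing.

An earlier theorem of Shelah \cite{Sh131} treats the \emph{a-models}, those that realize every strong type over each finite subset. Here the line is again absolute, and the theories with few a-models are the shallow, superstable theories with NDOP. Between the class of all models and the class of a-models lies the class of $\aleph_0$-saturated models. Question~4.1(2) of \cite{Sh702} asks for a Main Gap for this class.

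We prove that there is no theorem of the same kind for $\aleph_0$-saturated models. Whether the $\aleph_0$-saturated models of one explicit theory can be classified may depend on the universe of sets.

\begin{Definition}
Put $\cc=2^{\aleph_0}$. For a complete theory $T$, let $I_s(\lambda,T)$ be the number of isomorphism types of $\aleph_0$-saturated models of $T$ of cardinality $\lambda$.
\end{Definition}

Our theories have two sorts, the first of which is an abelian group with some distinguished subgroups.

\begin{Theorem}\label{main}
For every $m\ge1$ there is a complete, decidable, unidimensional, superstable theory $T_m$, with exactly one a-model of each size $\lambda>\cc$, for which the following are equivalent.
\begin{enumerate}
\item $\cc<\aleph_m$;
\item any two $\aleph_0$-saturated models of $T_m$ with isomorphic first sorts are isomorphic;
\item $I_s(\lambda,T_m)=2^{\cc}$ for every $\lambda\ge\cc$;
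\item $I_s(\lambda,T_m)<2^\lambda$ for some $\lambda\ge\cc$.
\end{enumerate}
\end{Theorem}

The theory $T_1$ shows in ZFC that the dividing line for a-models is wrong for $\aleph_0$-saturated models. The theory $T_2$ has boundedly many $\aleph_0$-saturated models in each cardinality if the Continuum Hypothesis holds, and the maximal number if it fails. So the line cannot be repaired by adding absolute conditions. Nor is it enough to let these conditions mention the size of the continuum.

\begin{Theorem}\label{second}
There is a complete, decidable, unidimensional, superstable theory $T^*$ such that, for every $\lambda\ge\cc$,
\begin{enumerate}
\item $I_s(\lambda,T^*)=2^{\cc}$ if the ideal of Lebesgue null sets has cofinality $\aleph_1$;
\item $I_s(\lambda,T^*)=2^\lambda$ if Martin's Axiom holds and $\cc=\aleph_2$.
\end{enumerate}
Each hypothesis is consistent with ``$\cc=\aleph_2$ and $2^\kappa=\kappa^+$ for all uncountable $\kappa$.''
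\end{Theorem}

These results concern the dividing line. They do not refute the bare numerical statement that, within a given universe, every theory has either few or the maximal number of $\aleph_0$-saturated models. We do not know whether ZFC proves that statement.

Two older ideas enter the construction. Torsors indexed by finite sets and linked by a parity relation appear in the example of Hart and Shelah \cite{HS} and in the polygroupoids of Goodrick, Kim and Kolesnikov \cite{GKK}. The dependence of homological dimension on the cardinals $\aleph_m$ is due to Pierce \cite{Pierce}, Osofsky \cite{Osofsky}, Goblot \cite{Goblot} and Mitchell \cite{Mitchell}. In \cite{HS}, the cardinal that is compared with $\aleph_m$ is the size of the model. Here it is the number of types over the empty set, so the same behavior occurs in every large cardinality.

In Section~2 we introduce a cochain complex and find coefficients for which its cohomology is non-zero. In Section~3 we define the theories and characterize their $\aleph_0$-saturated models. In such a model, every pair of group elements carries a cohomology class. In Section~4 we use these classes to count models, and in Section~5 we prove the two theorems. Section~6 records some consequences. The standard vanishing results that we need are proved in the Appendix.

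\medskip
\centerline{\bf Throughout, $m\ge1$ is an integer and every group is a vector space over $\FF$.}

\section{Cochains on a family of subsets of $\omega$}

We regard $R=\Pw$ as a ring under symmetric difference and intersection, and \emph{module} means $R$-module. Any product $\prod_{n<\omega}V_n$ of groups is a module: $ag$ agrees with $g$ on $a$ and is zero elsewhere. We write $[S]^j$ for the set of $j$-element subsets of $S$, and $a\subseteq^*b$ if $a\setminus b$ is finite.

\begin{Definition}
A \emph{family} is a set $S$ together with subsets $\sigma_s\subseteq\omega$ for $s\in S$, not necessarily distinct. For finite $u\subseteq S$ put $\sigma_u=\bigcap_{s\in u}\sigma_s$, with $\sigma_\emptyset=\omega$.

For a module $N$ and $j\ge-1$, let $C^j(S;N)$ be the group of functions $z$ on $[S]^{j+1}$ with $z(u)\in\sigma_uN$ for all $u$. Define $\delta:C^j(S;N)\to C^{j+1}(S;N)$ by
$$\delta z(u)=\sigma_u\sum_{s\in u}z(u\setminus\{s\}).$$
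Then $\delta\delta=0$, since each term occurs twice. We call $z$ a \emph{cocycle} if $\delta z=0$, and we call $\varphi$ a \emph{primitive} of $z$ if $\delta\varphi=z$. For $j\ge0$, $H^j(S;N)$ is the group of cocycles in $C^j(S;N)$ modulo those with a primitive in $C^{j-1}(S;N)$.
\end{Definition}

Complexes of this form compute higher derived limits; see \cite{Bergfalk,CLH}. The following facts are proved in the Appendix. The second is a form of Goblot's theorem.

\begin{Fact}\label{vanish}
Let $S$ be a family and $N$ a module.
\begin{enumerate}
\item If $S$ is finite, $z\in C^m(S;N)$ is a cocycle and $S_0\subseteq S$, then every primitive of $z\res[S_0]^{m+1}$ extends to a primitive of $z$.
\item Suppose $D\subseteq S$, $|D|<\aleph_m$, and for every $s\in S$ there is $t\in D$ with $\sigma_s\subseteq^*\sigma_t$. Then $H^m(S;N)=0$.
\item If $N$ is a full product $\prod_nV_n$, then $H^m(S;N)=0$.
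\item Suppose $S'$ is a family and $\tau:S'\to S$ is onto, with $\sigma_s=\sigma_{\tau(s)}$ for all $s\in S'$. If $H^m(S;N)\ne0$, then $H^m(S';N)\ne0$.
\end{enumerate}
\end{Fact}

For independent families and for well-ordered chains of size $\aleph_m$, the non-vanishing of such cohomology with \emph{some} coefficients goes back to \cite{Pierce,Osofsky,Mitchell}. We need coefficients that can occur inside an $\aleph_0$-saturated model.

\begin{Definition}
Let $W=\prod_{n<\omega}\FF^{\,n}$, and let $e_0,\dots,e_{n-1}$ be the standard basis of $\FF^{\,n}$. Call $g\in W$ \emph{bounded} if there is $k$ such that every $g(n)$ lies in the span of the $e_i$ with $i<k$. The bounded elements form a submodule $B$. A module $\Gamma$ is \emph{admissible} if $B\subseteq\Gamma\subseteq W$.
\end{Definition}

\begin{Definition}\label{long}
A family $S$ is \emph{$m$-long} if there are distinct $s_\xi\in S$, for $\xi<\omega_m$, with the following property. For every finite $E\subseteq S$ there is $\gamma(E)<\omega_m$ such that
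$$\sigma_u\setminus\bigcup_{t\in E}\sigma_t\ \text{ is infinite}$$
for all finite, non-empty $u\subseteq\{s_\xi:\xi\ge\gamma(E)\}$.
\end{Definition}

The next lemma adapts the proof of Kuratowski's free set theorem \cite{Kur}.

\begin{Lemma}\label{free}
Suppose $S$ is $m$-long and $f$ maps $[S]^m$ to finite subsets of $S$. Then there are $u=\{u_0,\dots,u_m\}\subseteq S$, a function $h:S\to\{0,\dots,m\}$ and an infinite $a\subseteq\sigma_u$ such that, for every $i\le m$,
\begin{enumerate}
\item $h(u_i)=i$; and
\item if $t\in f(u\setminus\{u_i\})$ and $h(t)=i$, then $\sigma_t\cap a=\emptyset$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $D\subseteq S$ put $I(D)=\{\xi:s_\xi\in D\}$. By downward recursion we choose $S=D_m\supseteq\dots\supseteq D_0$ and elements $u_i=s_{\xi_i}$, $1\le i\le m$, satisfying:
\begin{itemize}
\item[(a)] $s_{\gamma(E)}\in D_i$ for every finite $E\subseteq D_i$;
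\item[(b)] the order type of $I(D_i)$ has cofinality $\omega_i$;
\item[(c)] for $i\ge1$, $\xi_i\in I(D_i)$ and $\xi_i$ exceeds every member of $I(D_{i-1})$;
\item[(d)] for $i\ge1$, $f(w)\cap D_i\subseteq D_{i-1}$ for all $w\in[D_{i-1}\cup\{u_{i+1},\dots,u_m\}]^m$.
\end{itemize}
Clearly $D_m=S$ satisfies (a) and (b). Suppose $i\ge1$ and that $D_i,u_{i+1},\dots,u_m$ are given. Call $D\subseteq D_i$ closed if (a) and (d) hold with $D$ in the role of $D_{i-1}$. These conditions are finitary. Hence unions of chains of closed sets are closed, and every subset of $D_i$ of size at most $\aleph_{i-1}$ lies in a closed set of size at most $\aleph_{i-1}$. If $D$ is such a closed set, then by (b) some member of $I(D_i)$ exceeds all of $I(D)$.

We can therefore build an increasing chain of length $\omega_{i-1}$ of closed sets of size at most $\aleph_{i-1}$, each containing some $s_\xi$ whose index exceeds all indices occurring earlier in the chain. Its union $D_{i-1}$ is closed, has size $\aleph_{i-1}$, and satisfies (b). Now choose $\xi_i$ as in (c).

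Let $h(t)$ be the least $i$ with $t\in D_i$. Put
$$E=f(\{u_1,\dots,u_m\})\cap D_0,\qquad u_0=s_{\gamma(E)},\qquad a=\sigma_u\setminus\bigcup_{t\in E}\sigma_t.$$
By (a), $u_0\in D_0$. So (c) gives both clause (1) and $\xi_i>\gamma(E)$ for $i\ge1$. In particular, $a$ is infinite. For $i\ge1$, (d) says that no $t\in f(u\setminus\{u_i\})$ has $h(t)=i$. For $i=0$, any such $t$ is in $E$. This proves (2).
\end{proof}

\begin{Proposition}\label{nonvanish}
If $S$ is $m$-long and $|S|\le\cc$, then $H^m(S;\Gamma)\neq0$ for some admissible $\Gamma$.
\end{Proposition}

\begin{proof}
Choose distinct reals $r_w\in(0,1)$ for $w\in[S]^m$. Define $g_w\in W$ by $g_w(n)=e_{\lfloor nr_w\rfloor}$ for $n\ge1$. For $v\in[S]^{m+1}$ put
$$z(v)=\sigma_v\sum_{w\in[v]^m}g_w.$$
As $z$ is the image under $\delta$ of $w\mapsto\sigma_wg_w$, it is a cocycle. Let $\Gamma$ be the submodule of $W$ generated by $B$ and all of the $z(v)$. Then $z\in C^m(S;\Gamma)$.

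Suppose that $z=\delta\varphi$ with $\varphi\in C^{m-1}(S;\Gamma)$. For every $w\in[S]^m$ there are $b_w\in B$, a finite $f(w)\subseteq S$ and coefficients $a_{w,v}\in R$ with
\begin{equation}\label{expand}
\varphi(w)=b_w+\sum_{v\in[f(w)]^{m+1}}a_{w,v}\,z(v).
\end{equation}
Obtain $u,h,a$ from Lemma~\ref{free}. Put $w_i=u\setminus\{u_i\}$ and $F=u\cup\bigcup_{i\le m}f(w_i)$. Let $k$ witness that all of $b_{w_0},\dots,b_{w_m}$ are bounded. Choose a positive $n\in a$ so large that the integers $\lfloor nr_w\rfloor$, for $w\in[F]^m$, are distinct and at least $k$. Define a linear map $\ell:\FF^{\,n}\to\FF$ by sending $g_w(n)$ to $1$ whenever $w\in[F]^m$ and $h[w]=\{1,\dots,m\}$, and sending all other standard basis vectors to $0$.

\medskip\noindent{\bf Claim.} For $v\in[F]^{m+1}$, $\ell(z(v)(n))=1$ if and only if $n\in\sigma_v$ and $h[v]=\{0,\dots,m\}$.

\medskip\noindent\emph{Proof.} If $n\notin\sigma_v$, then $z(v)(n)=0$. Otherwise, $\ell(z(v)(n))$ is the parity of the number of $w\in[v]^m$ with $h[w]=\{1,\dots,m\}$. This number is one if $h[v]=\{0,\dots,m\}$, two if $h[v]=\{1,\dots,m\}$, and zero in all other cases. \hfill$\dashv$

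\medskip
By the Claim, $\ell(z(u)(n))=1$. Now fix $i\le m$. If $v\in[f(w_i)]^{m+1}$ and $h[v]=\{0,\dots,m\}$, then $v$ contains some $t$ with $h(t)=i$, so $n\notin\sigma_v$ by Lemma~\ref{free}(2). Thus $\ell(z(v)(n))=0$ for every $v\in[f(w_i)]^{m+1}$. Also $\ell(b_{w_i}(n))=0$ by the choice of $k$. So $\ell(\varphi(w_i)(n))=0$ by \eqref{expand}. But $n\in\sigma_u$, hence $z(u)(n)=\sum_{i\le m}\varphi(w_i)(n)$. Applying $\ell$ gives $1=0$.
\end{proof}

\section{The theories $T(\sigma,m)$}

In this section and the next, fix a continuous map $\sigma:2^\omega\to\Pw$. We view $2^\omega$ both as the group $\FF^{\,\omega}$ and as a family, with $\sigma_\eta=\sigma(\eta)$.

\subsection{Axioms and standard models}

The language has two sorts, $G$ and $X$. On $G$ there are $+$, $0$ and unary predicates $H_n,U_n$ for $n<\omega$. There are also a function $+:X\times G\to X$, a relation $P\subseteq X\times G^{m+2}$, and relations $Z_n\subseteq X^{m+1}\times G$ for $n<\omega$. We introduce notation as we list the axioms of $T(\sigma,m)$.

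\begin{itemize}
\item[(A1)] $G$ is an $\FF$-vector space, $H_n$ is a subgroup of index $2^n$, and $U_n$ is a subgroup of index $2$. For every $k$, the natural map $G\to\prod_{n<k}(G/H_n\times G/U_n)$ is onto.
\end{itemize}
Let $\pi_n:G\to V_n=G/H_n$ be the quotient map. Let $\pi$ be the resulting map from $G$ to the module $\Gh=\prod_nV_n$, and for a model $M$ put $\Gamma(M)=\pi[G]$. Define the homomorphism $\tau:G\to2^\omega$ by $\tau(g)(n)=0$ if and only if $g\in U_n$. We make $G$ a family by setting $\sigma_s=\sigma(\tau(s))$. As $\sigma$ is continuous, for each $n$ the condition ``$n\in\sigma_s$'' is a Boolean combination of finitely many formulas $U_i(s)$.

\begin{itemize}
\item[(A2)] $X$ is partitioned into non-empty fibers $X(b,c,w)$, for $b,c\in G$ and $w\in[G]^m$, and $G$ acts regularly on each fiber. The relation $P(x,b,c,s_1,\dots,s_m)$ holds exactly when the $s_i$ are distinct and $x\in X(b,c,\{s_1,\dots,s_m\})$.
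\end{itemize}
For $S\subseteq G$, a \emph{$(b,c)$-section on $S$} is a choice $x=(x_w:w\in[S]^m)$ of points $x_w\in X(b,c,w)$. When $|S|=m+1$, a section consists of $m+1$ points.

\begin{itemize}
\item[(A3)] If $Z_n(x_0,\dots,x_m,g)$ holds, then $x_0,\dots,x_m$ enumerate a $(b,c)$-section on a set $u\in[G]^{m+1}$ with $n\in\sigma_u$, for some $b,c$. For every such section $x$, the set of $g$ satisfying $Z_n$ is a coset $\rho_n(x)\in V_n$ that does not depend on the enumeration.
\end{itemize}
For a section $x$ on $u\in[G]^{m+1}$, put $\rho_n(x)=0$ when $n\notin\sigma_u$, and let $\rho(x)=(\rho_n(x))_{n<\omega}\in\sigma_u\Gh$. The \emph{defect} of a section $x$ on any $S\subseteq G$ is the cochain $z_x\in C^m(S;\Gh)$ given by $z_x(u)=\rho(x\res[u]^m)$.

\begin{itemize}
\item[(A4)] If $x$ is a section on $S$ and $x'_w=x_w+g_w$ for $w\in[S]^m$, then $z_{x'}=z_x+\delta\varphi$, where $\varphi(w)=\sigma_w\pi(g_w)$.
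\item[(A5)] The defect of every section is a cocycle.
\end{itemize}
The last two axioms are first order schemes. Indeed, each can be checked one coordinate $n$ at a time, on sets $S$ of size $m+1$ and $m+2$, respectively. We call a section \emph{flat} if its defect is zero.

\begin{Example}\label{standard}
Let $\Gamma$ be admissible and let $K$ be an infinite group. Put $G=\Gamma\times2^\omega\times K$, and interpret $H_n$ and $U_n$ so that $\pi$ and $\tau$ are the first two projections. As $B$ contains every finitely supported element of $W$, (A1) holds.

Let $\bar z=(z^{bc}:b,c\in G)$ be any system of cocycles in $C^m(G;\Gamma)$. Put $X(b,c,w)=\{(b,c,w)\}\times G$, with $G$ acting by translation. For the section $x$ on $u\in[G]^{m+1}$ with $x_w=(b,c,w,g_w)$, set
$$\rho(x)=z^{bc}(u)+\sigma_u\sum_{w\in[u]^m}\pi(g_w).$$
This defines a model $M(\Gamma,K,\bar z)$ of $T(\sigma,m)$, of cardinality $\cc+|K|$.
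\end{Example}

\subsection{The $\aleph_0$-saturated models}

\begin{Definition}
A model $M$ of $T(\sigma,m)$ is \emph{rich} if:
\begin{itemize}
\item[(R1)] $\Gamma(M)$ is a submodule of $\Gh$, and $(\pi,\tau):G\to\Gamma(M)\times2^\omega$ is onto, with infinite kernel;
\item[(R2)] for every finite subgroup $A\le G$ there is $y\in\Gamma(M)$ such that $y(n)\notin\pi_n[A]$ whenever $\pi_n[A]\ne V_n$;
\item[(R3)] $\rho(x)\in\Gamma(M)$ for every section $x$ on a set of size $m+1$.
\end{itemize}
\end{Definition}

In a rich model, the defect of a section on $S$ is thus a cocycle in $C^m(S;\Gamma(M))$.

\begin{Lemma}\label{arerich}
Every $\aleph_0$-saturated model is rich, as is every model $M(\Gamma,K,\bar z)$.
\end{Lemma}

\begin{proof}
By (A1), prescribing a coset of each of finitely many $H_n$ and $U_n$ defines an infinite subset of $G$. Let $M$ be $\aleph_0$-saturated. Given $g\in G$, $a\subseteq\omega$, $\eta\in2^\omega$ and a finite $F\subseteq G$, the conditions
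$$\pi(v)=a\pi(g),\qquad \tau(v)=\eta,\qquad v\notin F$$
form a finitely satisfiable set of formulas in $v$ over $F\cup\{g\}$. Realizing these types gives (R1). For (R2), realize the formulas $\pi_n(v)\notin\pi_n[A]$, for all $n$ with $\pi_n[A]\neq V_n$. For (R3), realize the formulas $\pi_n(v)=\rho_n(x)$, for all $n$. Each of these types uses only finitely many parameters.

In $M(\Gamma,K,\bar z)$, (R1) and (R3) are clear. For (R2), let $y(n)$ be the first $e_i$ outside $\pi_n[A]$, or $0$ if there is none. Any such $i$ is at most $\dim A$, so $y\in B\subseteq\Gamma$.
\end{proof}

\begin{Lemma}\label{extendflat}
Let $M$ be rich and let $S_0\subseteq S\subseteq G$ be finite. Every flat $(b,c)$-section on $S_0$ extends to a flat $(b,c)$-section on $S$.
\end{Lemma}

\begin{proof}
Extend the given section to any section $x$ on $S$. The cocycle $z_x\in C^m(S;\Gamma(M))$ vanishes on $[S_0]^{m+1}$. By Fact~\ref{vanish}(1), it has a primitive $\varphi\in C^{m-1}(S;\Gamma(M))$ vanishing on $[S_0]^m$. Choose $g_w\in G$ with $\pi(g_w)=\varphi(w)$, taking $g_w=0$ for $w\subseteq S_0$. By (A4), the section $(x_w+g_w)_w$ is flat.
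\end{proof}

\begin{Proposition}\label{complete}
$T(\sigma,m)$ is complete, and its $\aleph_0$-saturated models are exactly its rich models.
\end{Proposition}

\begin{proof}
A \emph{frame} in a rich model is a finite subgroup $A\le G$, together with a flat $(b,c)$-section $x^{bc}$ on $A$ for all $b,c\in A$. It generates the finite substructure
$$A\cup\{x^{bc}_w+g:\ b,c,g\in A,\ w\in[A]^m\}.$$
Let $M$ and $M'$ be rich. Suppose we are given a frame in each, and a group isomorphism $f:A\to A'$ that preserves every $H_n$ and $U_n$ in both directions. Extend $f$ by
$$x^{bc}_w+g\ \longmapsto\ (x')^{f(b)f(c)}_{f[w]}+f(g).$$
This is an isomorphism between the generated substructures. To see that it preserves $Z_n$, note that $\sigma_u=\sigma_{f[u]}$, and that by flatness and (A4), for $u\in[A]^{m+1}$ and $n\in\sigma_u$ we have
$$\rho_n\big((x^{bc}_w+g_w)_{w\in[u]^m}\big)=\pi_n\Big(\sum_wg_w\Big).$$
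Let $\mathcal F$ be the set of all maps obtained in this way. Taking $A=A'=\{0\}$ shows that $\mathcal F\neq\emptyset$.

\medskip\noindent{\bf Claim.} $\mathcal F$ is a back-and-forth system.

\medskip\noindent\emph{Proof.} By symmetry, it suffices to add a given element of $M$ to the domain of a given $f\in\mathcal F$.

First let $g\in G\setminus A$. Put $a_*=\{n:\pi_n(g)\notin\pi_n[A]\}$, and partition $\omega\setminus a_*$ into sets $a_d$, $d\in A$, such that $\pi_n(g)=\pi_n(d)$ for $n\in a_d$. The map $f$ induces a bijection of $\pi_n[A]$ with $\pi_n[A']$, and $|V_n|=|V'_n|$. Hence $\pi_n[A']\ne V_n'$ for $n\in a_*$. Choose $y\in\Gamma(M')$ as in (R2) for $A'$. By (R1) there is $g'\in G'\setminus A'$ with
$$\pi(g')=a_*y+\sum_{d\in A}a_d\,\pi(f(d)),\qquad\tau(g')=\tau(g).$$
For every $d\in A$ and $n<\omega$, we now have $g+d\in H_n$ if and only if $g'+f(d)\in H_n$, and likewise for $U_n$. So $g\mapsto g'$ extends $f\res A$ to a suitable isomorphism of $A+\langle g\rangle$ with $A'+\langle g'\rangle$. By Lemma~\ref{extendflat}, both frames extend to the larger subgroups; for a new pair $(b,c)$, apply the lemma with $S_0=\emptyset$. This yields the required member of $\mathcal F$.

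Now let $x\in X(b,c,w)$. By the first case we may assume that $b,c\in A$ and $w\subseteq A$. Then $x=x^{bc}_w+g$ for some $g\in G$, and it suffices to add $g$. \hfill$\dashv$

\medskip
Every model of $T(\sigma,m)$ has an $\aleph_0$-saturated elementary extension, which is rich by Lemma~\ref{arerich}. Completeness follows from the Claim.

Finally, let $M$ be rich and let $p$ be a type over a finite subset of $M$. Take an $\aleph_0$-saturated $M'$, and $f\in\mathcal F$ whose domain contains the parameters of $p$. As $f$ is elementary, $f(p)$ is realized in $M'$. Extending $f$ so that its range contains a realization shows that $M$ realizes $p$.
\end{proof}

\section{Split models and the number of models}

\begin{Definition}
A pair $(b,c)\in G^2$ is \emph{split} if there is a flat $(b,c)$-section on the whole of $G$. A model is \emph{split} if all pairs are.
\end{Definition}

Isomorphisms carry split pairs to split pairs. In the following, the \emph{first sort} of a model is the structure $(G,+,0,H_n,U_n)_{n<\omega}$.

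\begin{Lemma}\label{split}
Let $M$ and $M'$ be $\aleph_0$-saturated.
\begin{enumerate}
\item If $x$ is any $(b,c)$-section on $G$, then $(b,c)$ is split if and only if $z_x$ has a primitive in $C^{m-1}(G;\Gamma(M))$. In particular, $M$ is split if $H^m(G;\Gamma(M))=0$.
\item If $M$ and $M'$ are split, then every isomorphism of their first sorts extends to an isomorphism of $M$ with $M'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Every $(b,c)$-section on $G$ has the form $(x_w+g_w)_w$. The cochains $w\mapsto\sigma_w\pi(g_w)$ are exactly the members of $C^{m-1}(G;\Gamma(M))$. So (1) follows from (A4).

(2) Choose a flat section on the whole group for every pair in each model, and extend the isomorphism by the formula used in the proof of Proposition~\ref{complete}.
\end{proof}

\begin{Lemma}\label{sorts}
For every $\lambda\ge\cc$, the $\aleph_0$-saturated models of size $\lambda$ have exactly $2^{\cc}$ first sorts, up to isomorphism.
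\end{Lemma}

\begin{proof}
Let $M$ be $\aleph_0$-saturated of size $\lambda$, so $|G|=\lambda$. Choosing a basis of each $V_n$ identifies $\Gamma(M)$ with a submodule of $W$. Let $K$ be the kernel of $(\pi,\tau)$. A surjection of vector spaces has a linear section, so by (R1) the first sort is isomorphic to $\Gamma(M)\times2^\omega\times K$, with $\pi$ and $\tau$ the projections. There are at most $2^{\cc}$ possibilities for $\Gamma(M)$. The infinite group $K$ is determined by its cardinality. This is $\lambda$ if $\lambda>\cc$, and takes at most $\cc$ values if $\lambda=\cc$. The upper bound follows.

For the lower bound, note that $J(M)=\{a\subseteq\omega:a\Gh\subseteq\Gamma(M)\}$ is an isomorphism invariant of the first sort. Let $J$ be any of the $2^{\cc}$ non-principal maximal ideals on $\omega$, and put
$$\Gamma_J=B+\{g\in W:\operatorname{supp}(g)\in J\}.$$
For $|K|=\lambda$, the model $M=M(\Gamma_J,K,\bar 0)$ is $\aleph_0$-saturated, and $J\subseteq J(M)$. If $a\notin J$, let $g(n)=e_{n-1}$ for all positive $n\in a$, and $g(n)=0$ otherwise. Removing a member of $J$ from $a$ leaves an infinite set, so $g\notin\Gamma_J$. Thus $J(M)=J$.
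\end{proof}

\begin{Proposition}\label{count}
Let $T=T(\sigma,m)$ and $\lambda\ge\cc$.
\begin{enumerate}
\item Suppose $D\subseteq2^\omega$, $|D|<\aleph_m$, and for every $\eta\in2^\omega$ there is $\nu\in D$ with $\sigma(\eta)\subseteq^*\sigma(\nu)$. Then every $\aleph_0$-saturated model of $T$ is split, and $I_s(\lambda,T)=2^{\cc}$.
\item If the family $2^\omega$ is $m$-long, then $I_s(\lambda,T)=2^\lambda$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Let $M$ be $\aleph_0$-saturated. By (R1) we can choose a $\tau$-preimage in $G$ of each member of $D$. Applying Fact~\ref{vanish}(2) to this set gives $H^m(G;\Gamma(M))=0$. Now use Lemmas~\ref{split} and \ref{sorts}.

(2) By Proposition~\ref{nonvanish}, choose an admissible $\Gamma$ with $H^m(2^\omega;\Gamma)\neq0$. Let $|K|=\lambda$ and $G=\Gamma\times2^\omega\times K$. By Fact~\ref{vanish}(4), some cocycle $z\in C^m(G;\Gamma)$ has no primitive in $C^{m-1}(G;\Gamma)$. For any $E\subseteq G^2$, let $M_E=M(\Gamma,K,\bar z)$, where
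$$z^{bc}=\begin{cases}z&\text{if }(b,c)\in E,\\0&\text{otherwise.}\end{cases}$$
Then $M_E$ has size $\lambda$, and it is $\aleph_0$-saturated by Lemma~\ref{arerich} and Proposition~\ref{complete}. The section $w\mapsto(b,c,w,0)$ has defect $z^{bc}$. So by Lemma~\ref{split}(1), $E$ is precisely the set of pairs that are not split in $M_E$. Hence $M_E\cong M_{E'}$ implies $(G,E)\cong(G,E')$. There are $2^\lambda$ non-isomorphic binary relations on a set of size $\lambda$.
\end{proof}

For a-models, by contrast, neither $\sigma$ nor $m$ matters.

\begin{Proposition}\label{amodels}
$T(\sigma,m)$ is superstable and has exactly one a-model of each size $\lambda>\cc$. Consequently it is unidimensional.
\end{Proposition}

\begin{proof}
The arguments for (R1), (R2) and the first case of the Claim in Proposition~\ref{complete}, with the frames omitted, use only (A1). They show that the theory of the first sort eliminates quantifiers. Thus a non-algebraic $1$-type over a model of that theory is determined by a choice of cosets of the $H_n$ and $U_n$, and the theory is stable in every cardinal $\ge\cc$. The model $M(W,K,\bar0)$ is interpretable in its first sort. As $T(\sigma,m)$ is complete, it is superstable. In particular it has a saturated model, which is an a-model, of each size $\lambda>\cc$.

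Each coset of $H_n$ lies in $\operatorname{acl}^{eq}(\emptyset)$. So by (A1), every a-model $M$ has $\Gamma(M)=\Gh$. By Fact~\ref{vanish}(3) and Lemma~\ref{split}(1), $M$ is split. If $|M|=\lambda>\cc$, then its first sort is isomorphic to $W\times2^\omega\times K$ with $|K|=\lambda$, and Lemma~\ref{split}(2) gives uniqueness.

Hence every a-model of size greater than $\cc$ is saturated. For superstable theories this is one of the equivalent forms of unidimensionality; see \cite[V.2]{Shc}.
\end{proof}

\section{Dependence on the continuum}

It remains to choose $\sigma$. Both choices below are recursive. The resulting theories are therefore recursively axiomatized and complete, hence decidable, and they are the same sets of sentences in every forcing extension. Proposition~\ref{amodels} applies to all of them.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a recursive enumeration $((k_n,A_n):n<\omega)$ of all pairs $(k,A)$ with $k<\omega$ and $A\subseteq2^k$. Put
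$$\sigma(\eta)=\{n:\eta\res k_n\in A_n\},\qquad T_m=T(\sigma,m).$$
This is the usual independent family: if $u,E\subseteq2^\omega$ are finite and disjoint, then $\sigma_u\setminus\bigcup_{\nu\in E}\sigma(\nu)$ is infinite. Indeed, for every sufficiently large $k$ it contains the index of the pair $(k,\{\eta\res k:\eta\in u\})$.

$(1)\Rightarrow(2)$: Apply Proposition~\ref{count}(1) with $D=2^\omega$, and then Lemma~\ref{split}(2).

$(2)\Rightarrow(3)$ is Lemma~\ref{sorts}, and for $(3)\Rightarrow(4)$ take $\lambda=2^{\cc}$.

$(4)\Rightarrow(1)$: Suppose $\cc\ge\aleph_m$, and choose distinct $s_\xi\in2^\omega$ for $\xi<\omega_m$. Given a finite $E$, let $\gamma(E)$ exceed every $\xi$ with $s_\xi\in E$. By independence, this witnesses that $2^\omega$ is $m$-long. So $I_s(\lambda,T_m)=2^\lambda$ for all $\lambda\ge\cc$, by Proposition~\ref{count}(2).
\end{proof}

For Theorem~\ref{second} we use Bartoszy\'nski's description of the cardinal invariants of the null ideal $\mathcal N$; see \cite[Section~2.3]{BJ}. Let $\ell^1_+$ be the set of summable sequences of non-negative reals, ordered by eventual domination.

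\begin{Fact}\label{null}
$\ell^1_+$ has a cofinal subset of size $\operatorname{cof}(\mathcal N)$, and every subset of size less than $\operatorname{add}(\mathcal N)$ is bounded. Under Martin's Axiom, $\operatorname{add}(\mathcal N)=\cc$.
\end{Fact}

\begin{proof}[Proof of Theorem~\ref{second}]
For $a\subseteq\omega$ put $\mu(a)=\sum_{n\in a}1/(n+1)$, and call $a$ \emph{summable} if $\mu(a)<\infty$. Define $\sigma(\eta)$ by recursion on $n$:
$$n\in\sigma(\eta)\iff\eta(n)=1\ \text{ and }\ \mu\big((\sigma(\eta)\cap n)\cup\{n\}\big)\le1.$$
The range of $\sigma$ is $\{a:\mu(a)\le1\}$, so every summable set differs finitely from some $\sigma(\eta)$. Put $T^*=T(\sigma,2)$.

For summable $a$, let $f_a(n)=1/(n+1)$ for $n\in a$ and $f_a(n)=0$ otherwise. For $g\in\ell^1_+$, the set $a_g=\{n:g(n)\ge1/(n+1)\}$ is summable. If $g$ eventually dominates $f_a$, then $a\subseteq^*a_g$. Thus Fact~\ref{null} also holds for the summable sets, ordered by $\subseteq^*$.

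(1) If $\operatorname{cof}(\mathcal N)=\aleph_1$, then the hypothesis of Proposition~\ref{count}(1) holds with $m=2$.

(2) Assume Martin's Axiom and $\cc=\aleph_2$, and enumerate the summable sets as $(b_\xi:\xi<\omega_2)$. The complement of a summable set has an infinite summable subset. So we can recursively choose $s_\xi\in2^\omega$ such that $b_\xi\subseteq^*\sigma(s_\xi)$ and, for all $\zeta<\xi$, $\sigma(s_\zeta)\subseteq^*\sigma(s_\xi)$ and $\sigma(s_\xi)\setminus\sigma(s_\zeta)$ is infinite.

Given a finite $E\subseteq2^\omega$, choose $\beta$ with $\bigcup_{\nu\in E}\sigma(\nu)=b_\beta$, and put $\gamma(E)=\beta+1$. For every finite, non-empty $u\subseteq\{s_\xi:\xi\ge\gamma(E)\}$,
$$\sigma(s_{\beta+1})\setminus\sigma(s_\beta)\ \subseteq^*\ \sigma_u\setminus b_\beta,$$
and the left side is infinite. So $2^\omega$ is $2$-long, and Proposition~\ref{count}(2) applies.

Finally, start from a model of GCH. The countable support iteration of Sacks forcing of length $\omega_2$ gives $\operatorname{cof}(\mathcal N)=\aleph_1$, and the usual finite support iteration of length $\omega_2$ gives Martin's Axiom; see \cite{BJ}. In both extensions, $\cc=\aleph_2$ and $2^\kappa=\kappa^+$ for all uncountable $\kappa$.
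\end{proof}

\section{Consequences for the Main Gap}

Say that $T$ has \emph{many} $\aleph_0$-saturated models if $I_s(\lambda,T)=2^\lambda$ for all sufficiently large $\lambda$.

\begin{Corollary}\label{forcing}
Some ccc forcing makes $T_2$ have many $\aleph_0$-saturated models. Some forcing that adds no reals makes $I_s(\lambda,T_2)=2^{\cc}$ hold for all $\lambda\ge\cc$.
\end{Corollary}

\begin{proof}
For the first statement, add $\aleph_2$ Cohen reals. For the second, add a map from $\omega_1$ onto the reals by countable conditions. In each case apply Theorem~\ref{main} in the extension.
\end{proof}

The second forcing also excludes many definitions that are not themselves absolute.

\begin{Corollary}
If ZFC is consistent, then there is no formula $\Phi$ of second order arithmetic for which ZFC proves that a countable, complete theory $T$ has many $\aleph_0$-saturated models if and only if $\Phi(T)$ holds.
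\end{Corollary}

\begin{proof}
In a model of $\cc\ge\aleph_2$, such a $\Phi$ would hold of $T_2$. It would continue to hold after any forcing that adds no reals, contradicting Corollary~\ref{forcing}.
\end{proof}

\begin{Remark}
Our theories have continuum many types over the empty set. Saturation uses these types twice: it makes $\tau$ onto, and it makes $\Gamma(M)$ a module over all of $\Pw$. We do not know whether there is an absolute dividing line for the $\aleph_0$-saturated models of small theories.
\end{Remark}

\appendix
\section{Appendix}

We prove Fact~\ref{vanish}. The arguments are the standard ones for derived limits. Here $S$ is a family and $N$ is a module.

\begin{Lemma}\label{cone}
If some $\sigma_t$, $t\in S$, acts as the identity on $N$, then $H^j(S;N)=0$ for all $j\ge0$. The same conclusion holds if $N=\{n\}N$ for some $n<\omega$.
\end{Lemma}

\begin{proof}
Given a cocycle $z$, put $\varphi(w)=z(w\cup\{t\})$ if $t\notin w$, and $\varphi(w)=0$ otherwise. If $t\in u$, then $\delta\varphi(u)=z(u)$ directly. If $t\notin u$, this equation is the identity $\delta z(u\cup\{t\})=0$. For the second statement, either $n\in\sigma_t$ for some $t\in S$, and the first statement applies, or $C^j(S;N)=0$ for all $j\ge0$.
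\end{proof}

\begin{Lemma}\label{onepoint}
Suppose $S=S_0\cup\{s\}$ with $s\notin S_0$, $j\ge1$, and $H^{j-1}(S_0;\sigma_sN)=0$. If $z\in C^j(S;N)$ is a cocycle, then every primitive $\varphi$ of $z\res[S_0]^{j+1}$ extends to a primitive of $z$.
\end{Lemma}

\begin{proof}
Define $y\in C^{j-1}(S_0;\sigma_sN)$ by $y(w)=z(w\cup\{s\})+\sigma_s\varphi(w)$. Since $\delta\varphi=z$ on $S_0$, we have $\delta y(u)=\delta z(u\cup\{s\})=0$ for all $u\in[S_0]^{j+1}$. So $y=\delta\chi$ for some $\chi\in C^{j-2}(S_0;\sigma_sN)$. Put $\varphi(v\cup\{s\})=\chi(v)$ for $v\in[S_0]^{j-1}$. Then for $w\in[S_0]^j$,
$$\delta\varphi(w\cup\{s\})=\sigma_s\varphi(w)+\delta\chi(w)=z(w\cup\{s\}),$$
as required.
\end{proof}

\begin{Lemma}\label{goblot}
For $k<\omega$, if $|S|<\aleph_k$, then $H^j(S;N)=0$ for all $j\ge k$ and all $N$.
\end{Lemma}

\begin{proof}
We use induction on $k$. First let $S=\{t_1,\dots,t_r\}$ be finite and let $z\in C^0(S;N)$ be a cocycle. Put $a_i=\sigma_{t_i}\setminus\bigcup_{l<i}\sigma_{t_l}$ and $y=\sum_ia_iz(\{t_i\})$. For $s\in S$, the cocycle identity gives $\sigma_sa_iz(\{t_i\})=a_iz(\{s\})$. Hence $\sigma_sy=z(\{s\})$, and $H^0(S;N)=0$. For $j\ge1$, induct on $j$, building a primitive one point at a time by Lemma~\ref{onepoint}. This settles $k=0$.

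Now suppose $|S|\le\aleph_k$ and $j\ge k+1$. Well order $S$ so that every proper initial segment has size less than $\aleph_k$. Given a cocycle, build an increasing sequence of primitives on the initial segments, taking unions at limits. At successor steps, Lemma~\ref{onepoint} applies by the inductive hypothesis.
\end{proof}

\begin{proof}[Proof of Fact~\ref{vanish}]
(1) Add the points of $S\setminus S_0$ one at a time, using Lemmas~\ref{onepoint} and \ref{goblot}.

(2) Let $z\in C^m(S;N)$ be a cocycle. By Lemma~\ref{goblot}, it has a primitive on $D$. We extend this along a well ordering of $S\setminus D$. By Lemma~\ref{onepoint}, it suffices to show that $H^{m-1}(S_0;\sigma_sN)=0$ whenever $D\subseteq S_0\subseteq S$ and $s\in S$. Choose $t\in D$ with $\sigma_s\subseteq^*\sigma_t$. Then
$$\sigma_sN=(\sigma_s\cap\sigma_t)N\ \oplus\bigoplus_{n\in\sigma_s\setminus\sigma_t}\{n\}N.$$
The sum is finite, and Lemma~\ref{cone} applies to each summand.

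(3) The complex with coefficients in $\prod_nV_n$ is the product of the complexes with coefficients in $\{n\}N$. Apply Lemma~\ref{cone} to each factor.

(4) For a cochain $z$ on $S$, put $z'(u)=z(\tau[u])$ if $\tau$ is injective on $u$, and $z'(u)=0$ otherwise. We check that $\delta(z')=(\delta z)'$. This is clear at any $u$ on which $\tau$ is injective. If $\tau$ is not injective on $u$, then it is injective either on none of the sets $u\setminus\{s\}$, or on exactly two, which have the same image. So both sides vanish at $u$. Thus $z'$ is a cocycle if $z$ is. Restricting a primitive of $z'$ to a subset of $S'$ that $\tau$ maps bijectively onto $S$ would give a primitive of $z$.
\end{proof}

\end{document}
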